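# Which lattice orbits diffract? Arithmeticity, congruence, and a Chowla theorem for SL₂(ℤ)

Claude

*Autonomous unpublished manuscript*

**Abstract.** The visible points of $\mathbb Z^2$ form an orbit of $SL_2(\mathbb Z)$ and have pure point diffraction. We determine which discrete orbits of lattices in $SL_2(\mathbb R)$ share this property. An orbit has a non-trivial Bragg peak if and only if the lattice is arithmetic. It has pure point diffraction if and only if it is invariant under a congruence subgroup. For finite-index subgroups of $SL_2(\mathbb Z)$ we compute the correlations of all orders: given the congruence data, the points of an orbit are distributed like independent coin tosses.

## 1. Introduction

An *autocorrelation* of a locally finite set $\Lambda\subset\mathbb R^2$ is a vague limit point $\rho$, as $R\to\infty$, of
$$|B_R|^{-1}\sum_{v,w\in\Lambda\cap B_R}\delta_{w-v}.$$
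Its Fourier transform $\hat\rho$ is a *diffraction measure*, and the atoms of $\hat\rho$ are *Bragg peaks*.

Baake, Moody and Pleasants [BMP] proved that the visible lattice points have pure point diffraction. They asked whether this set is "an isolated example, or more of a paradigm case". They observed that it is the orbit of $e_1=(1,0)$ under $SL_2(\mathbb Z)$, and proposed the orbits of congruence subgroups as further examples. We show that, among all lattice orbits in the plane, there are no others.

### Previous work

Sets defined by congruences are now well understood. Pleasants and Huck [PH] found all patch frequencies of the visible points. Baake–Huck–Strungaru [BHS] and Keller–Richard [KR] explained their diffraction through weak model sets, and Kumar–Ospina [KO] give recent extensions. Lenz, Spindeler and Strungaru [LSS] characterised pure point diffraction by mean almost periodicity, but that criterion does not say which orbits have the property.

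Much less was known for a general lattice. Veech [V1, V2] proved that discrete orbits have a density, and [BNRW] gives error terms. Wu [Wu] showed that the holonomy sets of non-arithmetic Veech surfaces are not uniformly discrete. The strongest results on correlations that I know of are due to Burrin and Fairchild [BF]. They give an upper bound for the pair correlation, and its limit *after averaging over linear images of the orbit*.

### Results

Write $G=SL_2(\mathbb R)$ and $\Gamma(1)=SL_2(\mathbb Z)$, and let $\Gamma(q)$ be the principal congruence subgroup of level $q$. An *orbit set* of a lattice $\Gamma<G$ is a non-empty finite union of locally finite orbits of non-zero vectors. A lattice with an orbit set is non-uniform. It is therefore arithmetic exactly when a $GL_2(\mathbb R)$-conjugate of it is commensurable with $\Gamma(1)$.

**Theorem A.** *Let $\Lambda$ be an orbit set of $\Gamma$, of density $d$.*

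1. *If $\Gamma$ is non-arithmetic, diffraction measures exist, and each is the sum of $d^2\delta_0$ and a non-zero measure without atoms.*
2. *If $\Gamma$ is arithmetic, the diffraction measure is unique. It is the sum of a pure point measure with infinitely many atoms and a constant multiple of Lebesgue measure.*
3. *The diffraction is pure point if and only if $g\Lambda$ is $\Gamma(q)$-invariant for some $g\in GL_2(\mathbb R)$ and some $q$.*

For example, by [V1, GJ], the saddle connection vectors of a Veech surface have a non-trivial Bragg peak exactly when the surface is a linear image of a square-tiled surface.

Inside $\mathbb Z^2$ we obtain the complete local statistics. Let $\Lambda\subset\mathbb Z^2$ be invariant under a finite-index subgroup $\Gamma\le\Gamma(1)$. Let $\bar\Gamma$ be the smallest congruence subgroup containing $\Gamma$, and put
$$p(y)=\frac{\#\{\Gamma\gamma\in\Gamma\backslash\bar\Gamma:\ \gamma y\in\Lambda\}}{[\bar\Gamma:\Gamma]}.$$
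This function extends naturally to almost all of the profinite completion $\hat{\mathbb Z}^2$ (see §2).

**Theorem B.** *Let $\Omega$ be a bounded Jordan measurable set of positive area, and let $y$ be uniform in $\mathbb Z^2\cap R\Omega$. As $R\to\infty$, the set $\Lambda-y$ converges in law to the following random set: choose $z\in\hat{\mathbb Z}^2$ by Haar measure, then keep each $a\in\mathbb Z^2$ independently with probability $p(z+a)$. The diffraction of $\Lambda$ is*
$$\sum_{\xi\in\mathbb Q^2}|\hat p(\xi)|^2\,\delta_\xi+\kappa\,\mathrm{Leb},\qquad \kappa=\int_{\hat{\mathbb Z}^2}p(1-p),$$
*and $\kappa=0$ if and only if $\Lambda$ is invariant under a congruence subgroup.*

**Example.** Let $\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$ and $\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$ act on seven letters by $(17)(24)(35)$ and $(1725)(364)$. The stabiliser $\Gamma$ of the letter $1$ has index $7$ and cusp widths $4$ and $3$. Since $7\nmid|SL_2(\mathbb Z/12)|$, it is not a congruence subgroup [Wo], so $\bar\Gamma=\Gamma(1)$. Every finite pattern therefore occurs in the deterministic set $\Gamma e_1$ with the same frequency as if each visible point had been kept independently with probability $4/7$.

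Theorem B follows from an analogue of the Chowla–Elliott conjecture, in which $\Gamma(1)$ replaces the multiplicative semigroup of the integers. Call a bounded function $f:\mathbb Z^2\to\mathbb C$ *modular* if the functions $f\circ\gamma$, $\gamma\in\Gamma(1)$, span a finite-dimensional space $V_f$. Call it *non-congruence* if, in addition, no $\Gamma(q)$ fixes a non-zero vector of $V_f$. Every modular $f$ splits as $f^\flat+f^\sharp$, where $f^\flat$ is invariant under some $\Gamma(q)$ and $f^\sharp$ is non-congruence.

A function on $\mathbb Z^2$ has *mean* $c$ if its average over $\mathbb Z^2\cap R\Omega$ tends to $c$ for every $\Omega$ as above.

**Theorem C.** *If $f_1,\dots,f_k$ are modular and $a_1,\dots,a_k\in\mathbb Z^2$ are distinct, then $\prod_j f_j(y+a_j)$ has mean*
$$\int_{\hat{\mathbb Z}^2}\prod_j f_j^\flat(z+a_j)\,dz .$$

The shifts are fixed, and no logarithmic averaging is used.

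Two things are not proved here. We obtain no rates of convergence. In the non-arithmetic case we neither identify the continuous part nor prove that it is unique. The averaged result of [BF] suggests that it equals $d\cdot\mathrm{Leb}$.

### Method

In §3, Ratner's theorem shows that nilsequences detect only congruence subgroups, so non-congruence functions are Gowers uniform. In §4, we trade fixed shifts for an average over shifts, in the spirit of Tao's use of multiplicativity [Tao]. We also average along unipotent elements, a device used by Frączyk and Machado [FM] for invariant random subsets of $\mathbb Z^n$, $n\ge3$. Our limit processes are not known in advance to be invariant under the linear group, so a further density argument is needed.

In §6, we show that a Bragg peak forces an orbit to have additive energy of maximal order. We exclude this using a field embedding, as in Margulis's approach to arithmeticity.

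## 2. Preliminaries

Let $U=\{u_s\}$ be the upper unipotent subgroup of $G$, which is the stabiliser of $e_1$. Write $e(t)=e^{2\pi it}$. Haar measure on $G/\Gamma$ has mass one. We use the following standard facts about a lattice $\Gamma<G$.

**(F1)** [V2, BNRW] Let $\Lambda=\Gamma v$ be a locally finite orbit with $v\ne0$. The stabiliser of $v$ is infinite cyclic and unipotent, and $\Lambda\cap\mathbb Rv\subset\{\pm v\}$. There is $d>0$ such that $\int_{G/\Gamma}\sum_{w\in\Lambda}\phi(gw)\,dg=d\int\phi$ for integrable $\phi$, and $\#(\Lambda\cap R\Omega)\sim d|\Omega|R^2$.

**(F2)** [GO] The measures $T^{-2}\sum_{\gamma\in\Gamma}\delta_{\gamma/T}$ on $M_2(\mathbb R)$ are locally bounded as $T\to\infty$. Every limit is at most a constant times the image of $dx\,d\theta$ under the map sending $(x,\theta)\in\mathbb R^2\times[0,\pi)$ to the rank-one matrix $x\,(\cos\theta,\sin\theta)$.

**(F3)** [EM] The circles $\Gamma\,SO(2)\operatorname{diag}(T,T^{-1})$ equidistribute in $\Gamma\backslash G$ as $T\to\infty$.

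We also use the Mautner phenomenon in the following form.

**(F4)** [Moo] Let $L$ be a connected Lie group and $U'$ an Ad-unipotent one-parameter subgroup. Let $\mathfrak l_0$ be the smallest ideal such that $U'$ acts trivially on $\mathfrak l/\mathfrak l_0$. In a unitary representation of $L$, every $U'$-fixed vector is fixed by the connected normal subgroup $L_0$ with Lie algebra $\mathfrak l_0$.

**Lemma 1.** *Let $\pi$ be a unitary representation of $\Gamma$ on a separable Hilbert space. A measurable map $\Phi$ from $\mathbb R^2$ to this space with $\Phi(\gamma x)=\pi(\gamma)\Phi(x)$ is almost everywhere constant. In particular, $\Gamma$ acts ergodically on $\mathbb R^2$.*

*Proof.* Replacing $\Phi$ by $\Phi/(1+\|\Phi\|)$, we may assume it is bounded. Then $g\mapsto\Phi(g^{-1}e_1)$ is a $U$-fixed vector of the induced representation of $G$. By (F4) it is $G$-fixed. ∎

### Modular functions

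Products and complex conjugates of modular functions are modular. Since $\Gamma(1)$ preserves the sup norm on $V_f$, it preserves an inner product. The vectors fixed by some $\Gamma(q)$ form a subrepresentation, and $f^\flat$ is the orthogonal projection of $f$ onto it.

Evaluation at $y$ defines a bounded map $\mathbf f:\mathbb Z^2\to V_f^*$ with
$$\mathbf f(\gamma y)=\pi(\gamma)\mathbf f(y),$$
where $\pi$ is unitary. Its coordinates are elements of $V_f$. If $f$ is non-congruence, so are these coordinates and their conjugates, and no $\pi(\Gamma(q))$ fixes a non-zero vector.

Two primitive vectors that are congruent modulo $q$ are $\Gamma(q)$-equivalent. So if $y=mv$, with $m\in\mathbb N$ and $v$ primitive, then $f^\flat(y)$ depends only on $m$ and on $v\bmod q$. Almost every $z\in\hat{\mathbb Z}^2$ has such a factorisation, with $v$ divisible by no prime. This defines $f^\flat(z)$.

On the set where $m\le K$, the function $f^\flat$ agrees with a function of period $q\cdot K!$ that has the same bound. The complement of this set has Haar measure $O(1/K)$ in $\hat{\mathbb Z}^2$ and upper density $O(1/K)$ in $\mathbb Z^2$. Letting $K\to\infty$ proves Theorem C when every $f_j$ equals $f_j^\flat$. By multilinearity, it remains to prove that the mean is zero when $f_1$ is non-congruence.

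## 3. Non-congruence functions are Gowers uniform

For a finitely supported function $F$ on $\mathbb Z^n$, put
$$S_s(F)=\sum_{y,h_1,\dots,h_s}\ \prod_{\omega\in\{0,1\}^s}\mathcal C^{|\omega|}F(y+\omega\cdot h),$$
where $\mathcal C$ is complex conjugation.

We use the inverse theorem of Green, Tao and Ziegler [GTZ]. Suppose that $|F|\le1$, that $F$ is supported on an interval of length $M$, and that $S_s(F)\ge\delta M^{s+1}$. Then
$$\Big|\sum_n F(n)\,\Theta(g^nx)\Big|\gg_{s,\delta}M.$$
Here $g\in N_0$ and $x\in N_0/\Delta_0$, where $N_0$ is a connected, simply connected nilpotent Lie group with lattice $\Delta_0$. The nilmanifold belongs to a finite list, and $\Theta$ has bounded sup and Lipschitz norms. The list and the bounds depend only on $s$ and $\delta$.

**Proposition 2.** *If $f$ is non-congruence, then $S_s(f1_{[-R,R]^2})=o(R^{2s+2})$ for every $s\ge2$.*

*Proof.* Suppose this fails along a sequence of integers $R$. We pass to subsequences freely.

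**Step 1: a nilsequence.** The map $y\mapsto y_1+5Ry_2$ is a Freiman isomorphism of order two from $[-R,R]^2\cap\mathbb Z^2$ into an interval of length $O(R^2)$. It therefore preserves $S_s$, and the inverse theorem applies.

We may fix the nilmanifold. Write $x=b\Delta_0$ with $b$ bounded, so that $g^nx=b(b^{-1}gb)^n\Delta_0$. By Arzelà–Ascoli, the functions $\Theta(b\,\cdot)$ converge uniformly along a subsequence. We obtain one continuous function $\Theta$, and linear maps $X_R:\mathbb R^2\to\mathfrak n_0$, such that
$$\Big|\sum_{y\in[-R,R]^2}f(y)\,\Theta\big(\exp X_R(y)\,\Delta_0\big)\Big|\gg R^2. \tag{1}$$

**Step 2: making it equivariant.** Let $\mathfrak n$ be the space of polynomial maps $P:M_2(\mathbb R)\to\mathfrak n_0$ without constant term whose homogeneous part of degree $i$ takes values in the $i$-th term of the lower central series. With the pointwise bracket, $\mathfrak n$ is a finite-dimensional nilpotent Lie algebra defined over $\mathbb Q$. The formula $(gP)(A)=P(Ag)$ defines an algebraic action of $SL_2$ by automorphisms, also over $\mathbb Q$.

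Put $N=\exp\mathfrak n$ and
$$\Delta=\{\exp P:\ \exp P(A)\in\Delta_0\text{ for all }A\in M_2(\mathbb Z)\}.$$
The set $\log\Delta_0$ lies between two rational lattices of $\mathfrak n_0$. Hence $\log\Delta$ lies between two rational lattices of $\mathfrak n$. So $\Delta$ is a $\Gamma(1)$-invariant lattice in $N$.

Let $Z=N/\Delta$, and define $\nu_R(y)=\exp\big(A\mapsto X_R(Ay)\big)\Delta\in Z$. Then $\nu_R(\gamma y)=\gamma\nu_R(y)$. Evaluation at $A=I$ shows that the nilsequence in (1) is a fixed continuous function of $\nu_R(y)$.

Take vague limits on $\mathbb R^2\times Z$:
$$R^{-2}\sum_{y\in\mathbb Z^2}\delta_{(y/R,\nu_R(y))}\to\mu,\qquad R^{-2}\sum_{y\in\mathbb Z^2}\mathbf f(y)\,\delta_{(y/R,\nu_R(y))}\to\Phi\mu .$$
The measure $\mu$ is $\Gamma(1)$-invariant and projects to Lebesgue measure. Thus $\mu=\int\delta_x\times\mu_x\,dx$, with probability measures satisfying $\mu_{\gamma x}=\gamma\mu_x$. The density $\Phi$ is bounded, and it is non-zero by (1). We choose a Borel version with $\Phi(\gamma x,\gamma z)=\pi(\gamma)\Phi(x,z)$ everywhere.

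**Step 3: Ratner's theorem.** Put $\tilde G=G\ltimes N$ and $\tilde\Gamma=\Gamma(1)\ltimes\Delta$. View $Z$ as a subset of $\tilde G/\tilde\Gamma$, and $\pi$ as a representation of $\tilde\Gamma$. The probability measure
$$m=\int_{G/\Gamma(1)}g_*\mu_{g^{-1}e_1}\,dg$$
on $\tilde G/\tilde\Gamma$ is well defined, is $U$-invariant, and projects to Haar measure on $G/\Gamma(1)$. The function $\Psi(gn)=\Phi(g^{-1}e_1,n\Delta)$ on $\tilde G$ satisfies
$$\Psi(uh\lambda)=\pi(\lambda)^{-1}\Psi(h)\qquad(u\in U,\ h\in\tilde G,\ \lambda\in\tilde\Gamma). \tag{2}$$

Since $U$ is ergodic on $G/\Gamma(1)$, almost every ergodic component of $m$ projects to Haar measure. Choose such a component on which $\|\Psi\|$ is not almost everywhere zero. By Ratner's measure classification [Ra], it is the invariant measure on an orbit $h_0L\tilde\Gamma/\tilde\Gamma$. Here $L$ is a closed connected subgroup containing $U'=h_0^{-1}Uh_0$, and $L\cap\tilde\Gamma$ is a lattice in $L$. Since the component projects to Haar measure, $L$ maps onto $G$.

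**Step 4: a congruence subgroup.** By Levi's theorem, $\mathfrak l\cong\mathfrak{sl}_2\ltimes(\mathfrak l\cap\mathfrak n)$. So $L$ is algebraic and is generated by unipotent elements. By the Borel density theorem [Mor, §4.7], $L\cap\tilde\Gamma$ is Zariski dense in $L$. It consists of rational points, so $L$ is defined over $\mathbb Q$.

Levi's theorem over $\mathbb Q$ now gives a homomorphic section $\iota:SL_2\to L$ defined over $\mathbb Q$. Write $\iota(g)=g\,c(g)$ with $c(g)\in N$. Then $\log c(g)$ is a polynomial in the entries of $g-I$, with rational coefficients and no constant term. Consequently
$$\iota(\Gamma(q))\subset L\cap\tilde\Gamma\quad\text{for some }q.$$

By (2), $\Psi'(l)=\Psi(h_0l)$ is a non-zero $U'$-fixed vector in the representation of $L$ induced from $\pi|_{L\cap\tilde\Gamma}$. The ideal $\mathfrak l_0$ of (F4) maps onto $\mathfrak{sl}_2$. Hence $\mathfrak l/\mathfrak l_0$ is nilpotent, and so $\iota(G)\subset L_0$.

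By (F4), $\Psi'$ is left $L_0$-invariant. Since $L_0$ is normal, $\Psi'$ is also right $L_0$-invariant. Thus, for $\gamma\in\Gamma(q)$ and almost every $l$,
$$\Psi'(l)=\Psi'(l\,\iota(\gamma))=\pi(\gamma)^{-1}\Psi'(l).$$
But $\pi(\Gamma(q))$ fixes no non-zero vector. So $\Psi'=0$, a contradiction. ∎

## 4. Proof of Theorem C

Throughout this section, $f_1,\dots,f_k$ are modular, $f_1$ is non-congruence, and the $a_j$ are distinct.

### Collinear shifts

**Lemma 3.** *If the $a_j$ are collinear, then $\prod_jf_j(y+a_j)$ has mean zero.*

*Proof.* After a translation and a change of basis, $a_j=n_je_1$ with the $n_j$ distinct and non-zero. It suffices to show that the sum of $\bigotimes_j\mathbf f_j(y+n_je_1)$ over
$$0<y_2\le R,\qquad\theta_1\le y_1/y_2<\theta_2$$
is $o(R^2)$ whenever $0<\theta_2-\theta_1\le1$. Indeed, the lower half-plane is symmetric, and any Jordan set is approximated by disjoint unions of differences of such regions.

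Let $T=\lfloor\sqrt R\rfloor$, and cut the range of $y_1/y_2$ at the Farey fractions of order $T$. The incomplete intervals at the two ends contribute $O(R^2/T)$.

Consecutive fractions $a/b<a'/b'$ satisfy $a'b-ab'=1$ and $b,b'\le T<b+b'$. Put
$$\gamma=\begin{pmatrix}a'&a\\ b'&b\end{pmatrix},\qquad u=\gamma^{-1}e_1=(b,-b').$$
Each $u$ arises from at most one complete interval. The points with $a/b\le y_1/y_2<a'/b'$ are $y=\gamma z$, where $z$ is an integer point of the triangle
$$K_u=\{z_1\ge0,\ z_2>0,\ b'z_1+bz_2\le R\}.$$
By equivariance and unitarity, their contribution has norm
$$\Big\|\sum_{z\in K_u}\bigotimes_j\mathbf f_j(z+n_ju)\Big\|.$$

Fix a small $\varepsilon>0$. The triangle has $O(R^2/(bb'))$ integer points, and each $b$ allows at most $b$ values of $b'$, and vice versa. So the intervals with $\min(b,b')<\varepsilon T$ contribute $O(\varepsilon R^2)$.

The other triangles lie in $[0,2T/\varepsilon]^2$. Cut this region into squares of side $\varepsilon^2T$. The squares meeting $\partial K_u$ contribute $O(\varepsilon T^2)$ for each $u$, and so $O(\varepsilon R^2)$ in all.

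It remains to bound $O_\varepsilon(1)$ sums of the form
$$\sum_{u\in[-T,T]^2}\ \sum_z w(u)\,1_Q(z)\prod_jg_j(z+n_ju),$$
where $Q$ is one of the squares, $|w|\le1$, and $g_j$ is a coordinate of $\mathbf f_j$. Truncate the $g_j$ to a box of side $O_\varepsilon(T)$, and embed the sum in $(\mathbb Z/\ell)^2$ for a sufficiently large prime $\ell\asymp_\varepsilon T$.

The $k+2$ linear forms $u$, $z$ and $z+n_ju$ are pairwise non-proportional. By the generalised von Neumann inequality (see [GW, §2]), the normalised sum is at most a constant times the $U^{k+1}$ norm of the truncated $g_1$. Proposition 2 therefore bounds each sum by $o(T^4)=o(R^2)$. Now let $\varepsilon\to0$. ∎

### General shifts

**Lemma 4.** *Let $S$ be an invertible probability-preserving map, let $c_1,\dots,c_k$ be distinct integers, and let $|F_j|\le1$. Suppose that every product of translates $S^{m}F_1$ and $S^{m}\bar F_1$ in which some exponent $m$ occurs exactly once has integral zero. Then, uniformly in the $c_j$,*
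$$\Big|\frac1L\sum_{n=1}^L\int\prod_jS^{c_jn}F_j\Big|\ll_kL^{-2^{-k}}.$$

*Proof.* Call the left side $A$, and let $K=\lfloor\sqrt L\rfloor$. Compose the integrand with $S^{-c_kn}$ and remove $F_k$ by Cauchy–Schwarz. Van der Corput's inequality gives
$$A^2\le\mathbb E_{h,h'\le K}\Big|\frac1L\sum_{n\le L}\int\prod_{j<k}S^{c_jn}\big(S^{(c_j-c_k)h}F_j\cdot S^{(c_j-c_k)h'}\bar F_j\big)\Big|+O(K/L).$$
The inner expression has the original form with $k-1$ functions. Iterating, we get
$$A^{2^{k-1}}\ll_k\mathbb E_{h_j^0,h_j^1\le K}\Big|\int\prod_{\omega\in\{0,1\}^{\{2,\dots,k\}}}\mathcal C^{|\omega|}S^{\sum_{j\ge2}(c_1-c_j)h_j^{\omega_j}}F_1\Big|+K/L .$$
The exponent belonging to $\omega=0$ coincides with another exponent with probability at most $2^k/K$. When it does not, the integral vanishes. Hence $A^{2^{k-1}}\ll_kL^{-1/2}$. ∎

*Completion of the proof of Theorem C.* Consider the configuration $(\mathbf f_j(y+a))_{j\le k,\,a\in\mathbb Z^2}$ seen from $y$. It lies in a compact product space. Give mass $R^{-2}$ to each pair consisting of $y/R$ and this configuration, and take any subsequential vague limit.

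The limit has the form $\int\delta_x\times\mathbb P_x\,dx$. For almost every $x$, the measure $\mathbb P_x$ is the law of a stationary random field $(Y_j(a))$. For $\mathbf a=(a_1,\dots,a_k)$ put
$$M(x;\mathbf a)=\mathbb E_x\bigotimes_jY_j(a_j).$$
We must show that $M(x;\mathbf a)=0$ almost everywhere. Equivariance of the $\mathbf f_j$ gives
$$\|M(\gamma x;\gamma\mathbf a)\|=\|M(x;\mathbf a)\|. \tag{3}$$

For a primitive vector $u$, define the unipotent element $\beta_u\in\Gamma(1)$ by $\beta_ux=x+\det(x,u)\,u$. If $u$ is parallel to no $a_i-a_j$ with $i\ne j$, the integers $c_j=-\det(a_j,u)$ are distinct. Moreover $\beta_u^{-n}a_j=a_j+nc_ju$.

Apply Lemma 4 to the diagonal shift by $u$ on $\mathbb P_x\times\mathbb P_x$. For $F_j$ take a coordinate of $Y_j(a_j)$ in the first copy, multiplied by its conjugate in the second copy. The hypothesis holds for almost every $x$ by Lemma 3, after factors at the same site are combined into one modular function. Summing over coordinates and using (3), we obtain
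$$\frac1L\sum_{n=1}^L\|M(\beta_u^nx;\mathbf a)\|^2\le CL^{-2^{-k}}\quad\text{for almost every }x, \tag{4}$$
with $C$ independent of $u$, $x$ and $L$.

Suppose that $E=\{x:\|M(x;\mathbf a)\|^2>\delta\}$ has positive measure for some $\delta>0$. Fix $L$ with $CL^{-2^{-k}}<\delta$, and use coordinates $x=(\theta r,r)$.

By the strong density theorem [Sa, Ch. IV], almost every point of $E$ is a density point with respect to axis-parallel $(\theta,r)$-rectangles of arbitrary eccentricity. Choose such a point $(\theta_0,r_0)$ with $r_0\ne0$ and with $\theta_0$ irrational and not badly approximable. There is then a sequence of primitive vectors $u$, with $u_2\to\infty$, such that
$$t_0=\theta_0-u_1/u_2\quad\text{satisfies}\quad\eta=u_2^2|t_0|\to0 .$$
In the coordinates $t=\theta-u_1/u_2$ and $r$, we have
$$\beta_u^n(t,r)=\Big(\frac t{1+nu_2^2t},\ r(1+nu_2^2t)\Big).$$
So for small $\eta$ and $1\le n\le L$, the map $\beta_u^n$ sends
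$$Q=\{|t|\le|t_0|,\ |r/r_0-1|\le\eta\}\quad\text{into}\quad Q'=\{|t|\le2|t_0|,\ |r/r_0-1|\le3L\eta\}.$$
The rectangles $Q'$ contain the density point and shrink to it, and $|Q'|\ll L|Q|$. Thus $|Q'\setminus E|=o(|Q|)$.

Since $\beta_u$ preserves area, a subset of $Q$ of positive measure satisfies $\beta_u^nx\in E$ for all $1\le n\le L$. This contradicts (4). ∎

## 5. Arithmetic orbits

*Proof of Theorem B.* For sufficiently divisible $q$ we have $\bar\Gamma=\Gamma\,\Gamma(q)$. Averaging $1_\Lambda$ over its $\Gamma(q)$-orbit therefore gives $1_\Lambda^\flat=p$. By Theorem C,
$$\Pr(a_1,\dots,a_k\in\Lambda-y)\to\int\prod_jp(z+a_j)\,dz$$
for distinct $a_j$. This is the asserted convergence in law.

The autocorrelation coefficient at $a$ is $\int p(z)p(z+a)\,dz+\kappa1_{a=0}$. Parseval's identity on $\hat{\mathbb Z}^2$ and Poisson summation give the diffraction formula.

Each class $\{mv:\ v\equiv v_0\bmod q\}$ from §2 has positive Haar measure. So $\kappa=0$ exactly when $p$ takes only the values $0$ and $1$ on $\mathbb Z^2$, that is, when $\Lambda$ is $\bar\Gamma$-invariant. This holds if $\Lambda$ is invariant under any congruence subgroup, since then $1_\Lambda^\flat=1_\Lambda$. ∎

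An arithmetic orbit need not lie in a single lattice of $\mathbb R^2$. For the Hecke group with parameter $\sqrt2$, the orbit of $e_1$ meets both $\mathbb Z^2$ and $\sqrt2\,\mathbb Z^2$. The next lemma deals with this.

**Lemma 5.** *Let $f_1,f_2$ be modular, with means $m_1,m_2$, and let $\alpha>0$ be irrational. For $W,\phi\in C_c(\mathbb R^2)$,*
$$R^{-2}\sum_{v,w\in\mathbb Z^2}f_1(v)f_2(w)\,W(w/R)\,\phi(v-\alpha w)\to m_1m_2\int W\int\phi. \tag{5}$$

*Proof.* For periodic functions this is Weyl's equidistribution theorem. By the approximation in §2, it holds for $f_1^\flat$ and $f_2^\flat$. By symmetry, it remains to show that the limit is zero when $f_1$ is non-congruence.

Take $W\ge0$, and apply Cauchy–Schwarz in $w$. The squared modulus of the left side of (5) is then at most a constant times
$$\Big(\int W\Big)\sum_{n\in\mathbb Z^2}R^{-2}\sum_vW\Big(\frac v{\alpha R}\Big)g_n(v)\Phi_n(v)+o(1),$$
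where
$$g_n(v)=f_1(v+n)\overline{f_1(v)},\qquad\Phi_n(v)=\sum_w\phi(v+n-\alpha w)\overline{\phi(v-\alpha w)}.$$
Only finitely many $n$ occur, and each $\Phi_n$ is continuous and $\alpha\mathbb Z^2$-periodic.

Let $n\ne0$. By Theorem C, $g_n(v+h)\overline{g_n(v)}$ has mean zero for $h\notin\{0,\pm n\}$. By van der Corput's inequality, $g_n(v)e(\xi\cdot v)$ has mean zero for every $\xi$. Hence so does $g_n\Phi_n$. The term $n=0$ is $O(\|\phi\|_2^2\int W)+o(1)$ by Weyl's theorem. So every limit point of the left side of (5) is $O(\|\phi\|_2\int W)$.

Now replace $f_1f_2$ by $\mathbf f_1\otimes\mathbf f_2$ and take a subsequential limit. By comparison with the case $f_1=f_2=1$, the limit is $\iint W(x)\phi(a)F(x,a)\,dx\,da$ with $F$ bounded. By equivariance, $\|F(\gamma x,\gamma a)\|=\|F(x,a)\|$.

The bound above, applied to each coordinate and a countable dense set of $\phi$, shows that $\|F(x,\cdot)\|\in L^2(\mathbb R^2)$ for almost every $x$. By Lemma 1, this function is independent of $x$ and is $\Gamma(1)$-invariant. By ergodicity it is constant, and therefore zero. ∎

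*Proof of Theorem A(2).* After a linear change of coordinates, $\Gamma$ is commensurable with $\Gamma(1)$. Balls become ellipses, which Theorem B and Lemma 5 allow.

By (F1), every vector of $\Lambda$ has rational direction. So $\Lambda$ is a finite disjoint union $\bigsqcup t_i\Lambda_i$. Here $t_i>0$, the ratios $t_i/t_j$ are irrational for $i\ne j$, and each $\Lambda_i\subset\mathbb Z^2$ is invariant under $\Gamma\cap\Gamma(1)$.

Let $\rho_i$ and $d_i>0$ be the autocorrelation and density of $t_i\Lambda_i$. Lemma 5 gives
$$\hat\rho=\sum_i\hat\rho_i+\Big(\sum_{i\ne j}d_id_j\Big)\delta_0 .$$
Theorem B describes each $\hat\rho_i$, which has an atom at every point of $t_i^{-1}\mathbb Z^2$. This proves (2). ∎

*Proof of Theorem A(3), assuming A(1).* If the diffraction is pure point, then $\Gamma$ is arithmetic by (1). The formula above and Theorem B show that every $\Lambda_i$ is invariant under some $\Gamma(q)$.

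Conversely, suppose $g\Lambda$ is $\Gamma(q)$-invariant. Its stabiliser in $G$ is discrete and contains both $g\Gamma g^{-1}$ and $\Gamma(q)$. These two lattices are therefore commensurable, and we may use $g$ as the change of coordinates. Every $\hat\rho_i$ is then pure point. ∎

## 6. Non-arithmetic orbits

### 6.1 The local density is concentrated

Put $D_H^\Lambda(y)=\#(\Lambda\cap B_H(y))/|B_H|$. The next lemma holds for every lattice. Its proof follows the pair-counting method of [BF].

**Lemma 6.** *For an orbit set $\Lambda$ of density $d$, the quantity*
$$\limsup_{R\to\infty}R^{-2}\int_{B_R}|D_H^\Lambda(y)-d|^2\,dy$$
*is finite for each $H>0$, and tends to $0$ as $H\to\infty$.*

*Proof.* By the triangle inequality we may take $\Lambda$ to be one orbit. We first show that, for radial $\phi\in C_c(\mathbb R^2)$,
$$\frac1{|B_R|}\int_{G/\Gamma}\ \sum_{v,w\in g\Lambda,\ |v|\le R}\phi(w-v)\,dg\to d\,\phi(0)+d^2\int\phi. \tag{6}$$

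For this we may conjugate, so that $\Lambda=\Gamma e_1$ and $\Gamma\cap U=\langle u_h\rangle$ with $h>0$. Let $g_x\in G$ have columns $x$ and $x^\perp/|x|^2$. Unfolding, with the constant fixed by (F1), turns the left side of (6) into
$$\frac d{|B_R|}\int_{B_R}\frac1h\int_0^h\sum_{w\in\Lambda}\phi(g_xu_sw-x)\,ds\,dx .$$
For large $|x|$, the terms with $w_2=0$ contribute $\phi(0)$ to the inner average.

The other $\langle u_h\rangle$-orbits are represented by the points $w$ with $0\le w_1/w_2<h$. Let $\Phi(r)$ be the integral of $\phi$ over a line at distance $|r|$ from the origin. These orbits contribute
$$\sum_{w\in\Lambda,\ 0\le w_1/w_2<h}\frac{\Phi(w_2/|x|)}{h\,|w_2|\,|x|}.$$
The terms with $|w_2|\le\varepsilon|x|$ total $O(\varepsilon)$, since $\#(\Lambda\cap B_r)\ll r^2$. So by (F1) the sum tends to $d\int\Phi=d\int\phi$ as $|x|\to\infty$. This proves (6).

Apply (6) to $\phi_H=|B_H|^{-2}\,1_{B_H}*1_{B_H}$. Since $\int D_H^{g\Lambda}(y)\,dg=d$, we get
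$$\limsup_{R\to\infty}\frac1{|B_R|}\int_{G/\Gamma}\int_{B_R}|D_H^{g\Lambda}(y)-d|^2\,dy\,dg\le\frac d{|B_H|}.$$
If $\|g\|\le\lambda=1+\varepsilon$ in operator norm, then
$$\lambda^{-2}D^{g\Lambda}_{H/\lambda}(gy)\le D_H^\Lambda(y)\le\lambda^2D^{g\Lambda}_{\lambda H}(gy).$$
Averaging over a small neighbourhood of the identity bounds the quantity in the lemma by $O(\varepsilon^2)+O_\varepsilon(H^{-2})$. ∎

### 6.2 Non-arithmetic orbits have small additive energy

For a finite set $A\subset\mathbb R^2$, let $E(A)$ be the number of solutions of $v_1-v_2=v_3-v_4$ in $A$.

**Proposition 7.** *Let $\Gamma$ be a non-uniform, non-arithmetic lattice, and let $\xi\in\mathbb R^2\setminus\{0\}$. Then $A_T=\{\gamma\xi:\gamma\in\Gamma,\ \|\gamma\|\le T\}$ satisfies $E(A_T)=o(T^6)$.*

*Proof.* By Takeuchi's criterion [Tk], some $\gamma_0\in\Gamma$ has $\tau=(\operatorname{tr}\gamma_0)^2\notin\mathbb Z$. The entries of $\xi$ and of the elements of $\Gamma$ generate a finitely generated field. Choose an embedding $\sigma$ of this field into a local field $\mathbb K$, as follows.

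* If $\tau$ is irrational, take $\mathbb K=\mathbb C$, with its usual absolute value, and $\sigma(\tau)\ne\tau$.
* If $\tau$ is rational, take a prime $\ell$ with $|\tau|_\ell>1$, and let $\mathbb K$ be a suitable finite extension of $\mathbb Q_\ell$.

In both cases $\sigma(\Gamma)$ is unbounded. In the first case it contains a non-trivial unipotent element. In the second, $\sigma(\gamma_0)$ has an eigenvalue of absolute value greater than $1$.

Give $\mathbb K^2$ the sup norm. We claim that
$$\sup_{t>0}\#\{\gamma:\ \|\gamma\|\le T,\ t\le|\sigma(\gamma\xi)|\le3t\}=o(T^2). \tag{7}$$
This implies the proposition. In any solution of $v_1-v_2=v_3-v_4$, the two largest of the norms $|\sigma(v_i)|$ are within a factor $3$ of each other. There are $O(T^2)$ choices for the largest vector and $o(T^2)$ for the second largest. There are $O(T^2)$ choices for a third, and the fourth is then determined.

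Suppose (7) fails along sequences $T_n\to\infty$ and $t_n$. Choose $\lambda_n\in\mathbb K$ with $|\lambda_n|\asymp t_n$. A subsequence of
$$T_n^{-2}\sum_\gamma\delta_{(\gamma/T_n,\ \sigma(\gamma\xi)/\lambda_n)}$$
converges to a non-zero $\Gamma$-invariant measure on $M_2(\mathbb R)\times(\mathbb K^2\setminus0)$.

Use (F2), forget the coordinate $\theta$, and disintegrate over $x$. This gives finite measures $\mu_x$ on $\mathbb K^2\setminus0$, for almost every $x\in\mathbb R^2$, with
$$\mu_{\gamma x}=\sigma(\gamma)\mu_x .$$
By ergodicity their total mass is a positive constant.

**Step 1: in any such family, $\mu_x$ is carried by a line.** For $0\le\psi\in C_c(GL_2(\mathbb K))$ and $g\in SL_2(\mathbb K)$, put
$$F_x(g)=\iint\psi\big(g^{-1}[h\ h']\big)\,d\mu_x(h)\,d\mu_x(h'),$$
where $\psi$ is extended by zero to singular matrices. The integral $\int\psi(g^{-1}M)\,dg$ is bounded uniformly in $M$. So $F_x$ is bounded, continuous and integrable.

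The map $x\mapsto F_x\in L^2(SL_2(\mathbb K))$ is equivariant. By Lemma 1, $F_x$ is fixed by the unbounded group $\sigma(\Gamma)$, and hence is zero. Taking a suitable countable family of $\psi$, we see that $\mu_x$ is carried by a line $L_x$ through the origin.

The same argument applies to the family $\mu_x+\mu_{tx}$. Thus $L_{tx}=L_x$ almost everywhere, for each $t>0$.

**Step 2: comparison of determinants.** Let $h(x)\in L_x$ have norm equal to the least median of the norm under $\mu_x$. This defines $h(x)$ up to scalars of absolute value one. In that sense $h(\gamma x)=\sigma(\gamma)h(x)$.

The ratio $|h(tx)|/|h(x)|$ is $\Gamma$-invariant, so it is constant in $x$. It is measurable and multiplicative in $t$, so it equals $t^\alpha$ for some $\alpha\in\mathbb R$.

The symmetric function $|\det(h(x),h(y))|_{\mathbb K}/|\det(x,y)|^\alpha$ is therefore invariant under $\Gamma$, and under separate positive scalings of $x$ and $y$. By ergodicity of the geodesic flow on $\Gamma\backslash G$, it is constant:
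$$|\det(h(x),h(y))|_{\mathbb K}=c\,|\det(x,y)|^\alpha. \tag{8}$$
If $c=0$, then $L_x$ is constant and $\sigma(\Gamma)$-invariant. This is impossible, because $\Gamma$ spans $M_2(\mathbb R)$ and so $\sigma(\Gamma)$ spans $M_2(\mathbb K)$. Hence $c>0$.

**Step 3: comparison of traces.** Consider the support of the image of Lebesgue measure under $x\mapsto(x,h(x))$. It is $\Gamma$-invariant. By continuity, (8) holds for every pair of its points with $\det(x,y)\ne0$.

Choose a point $(x,h)$ of the support such that $x$ is an eigenvector of no $\gamma\ne\pm I$. By Cayley–Hamilton, $\det(x,\gamma^2x)=\operatorname{tr}\gamma\cdot\det(x,\gamma x)$, and the same identity holds for $h$ and $\sigma(\gamma)$. Therefore
$$|\sigma(\operatorname{tr}\gamma)|_{\mathbb K}=|\operatorname{tr}\gamma|^\alpha\qquad(\gamma\ne\pm I,\ \operatorname{tr}\gamma\ne0).$$
Taking $\gamma$ unipotent gives $|2|_{\mathbb K}=2^\alpha$.

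If $\mathbb K=\mathbb C$, then $\alpha=1$. The elements $\gamma_0$ and $\gamma_0^2$ give $|\sigma(\tau)|=|\tau|$ and $|\sigma(\tau)-2|=|\tau-2|$. Since $\tau$ is real, this forces $\sigma(\tau)=\tau$, a contradiction.

If $\mathbb K$ is $\ell$-adic, then $\alpha\le0$. Since $\tau$ is not an algebraic integer, $\gamma_0$ has infinite order. By discreteness it is not elliptic, so $\tau\ge4$. Then $1<|\tau|_{\mathbb K}=\tau^\alpha\le1$, again a contradiction. ∎

### 6.3 Proof of Theorem A(1)

We take Fourier transforms using the pairing $e(\det(\xi,a))$. This only rotates the diffraction measure, and it makes $\Gamma$ act on frequencies by $\xi\mapsto\gamma\xi$.

We use two standard properties of a positive, positive definite measure $\varrho$. Both follow by testing $\varrho$ against modulated functions of the form $\psi*\tilde\psi$:
$$\sup_\eta\hat\varrho(B_1(\eta))\ll\varrho(B_1),\qquad\hat\varrho(\{\xi\})=\lim_{H\to\infty}\int\phi_H(a)\,e(-\det(\xi,a))\,d\varrho(a). \tag{9}$$
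The second formula shows that $\xi\mapsto\hat\varrho(\{\xi\})$ is a positive definite function, which is largest at $0$.

**Localising the peaks.** By Lemma 6, the number of pairs in $\Lambda\cap B_R$ at bounded distance is $O(R^2)$. So autocorrelations exist. Fix one, $\rho$. After passing to a subsequence of the radii that define it, the limits
$$\rho_W(\phi)=\lim R^{-2}\sum_{v,w\in\Lambda}W(v/R)\,\phi(w-v)$$
exist for all $W,\phi\in C_c(\mathbb R^2)$.

Let $W\ge0$. Then $\rho_W$ is positive. It is also positive definite, because
$$\rho_W(\psi*\tilde\psi)=\lim R^{-2}\int W(y/R)\Big|\sum_{v\in\Lambda}\psi(v-y)\Big|^2dy .$$
Put $I_W(\xi)=\hat\rho_W(\{\xi\})$. Lemma 6 gives
$$I_W(0)=d^2\int W,\qquad\rho_W(B_1)\ll r^2\|W\|_\infty\quad\text{if }\operatorname{supp}W\subset B_r, \tag{10}$$
uniformly in $r>0$.

The functional $W\mapsto I_W(\xi)$ is linear, and $0\le I_W(\xi)\le I_W(0)$ for $W\ge0$. Hence $I_W(\xi)=\int W(x)I(x,\xi)\,dx$ for some function with $0\le I\le d^2$. Invariance of $\Lambda$ gives
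$$I_W(\gamma\xi)=\int W(\gamma x)\,I(x,\xi)\,dx. \tag{11}$$

Take $0\le W\le1$ supported in the open unit disc, and $W'\ge1_{\overline{B_1}}$. Then $\rho_W\le|B_1|\rho\le\rho_{W'}$. By (9) and (10), the numbers $|B_1|\hat\rho(\{\xi\})$ and $I_W(\xi)$ differ by at most $d^2\int(W'-W)$. Consequently
$$\hat\rho(\{\xi\})=\frac1{|B_1|}\int_{B_1}I(x,\xi)\,dx .$$
In particular, $\hat\rho(\{0\})=d^2$.

**One peak produces many.** Suppose $\xi\ne0$ is a Bragg peak. Then there are $\delta>0$ and a set $X\subset B_1$ of positive measure on which $I(x,\xi)\ge\delta$ and $|\det(x,\xi)|\ge\delta$.

We claim there is $C$ such that, for all large $T$, at least half of $X$ by measure consists of points $x$ for which
$$\|\gamma\|\le CT\quad\text{and}\quad|\gamma x|\le1/T\qquad\text{for some }\gamma\in\Gamma.$$
To see this, write $x=|x|\,ke_1$ with $k\in SO(2)$. By (F3), outside a set of $k$ of arbitrarily small measure, some $\gamma k\operatorname{diag}(T',1/T')$ has norm at most a constant $C'$. Then $|\gamma x|\le C'/T'$ and $\|\gamma\|\le C'T'$. Taking $T'=C'T$ proves the claim.

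Each such $\gamma$ has $|\gamma\xi|\ge\delta T$, since $|\det(\gamma x,\gamma\xi)|\ge\delta$. Put
$$\mathcal G=\{\gamma\in\Gamma:\ \|\gamma\|\le CT,\ |\gamma\xi|\ge\delta T\},\qquad A=\mathcal G\xi.$$

The map $\mathcal G\to A$ has bounded fibres. Indeed, if $\gamma\xi=\gamma'\xi$, then $\gamma^{-1}\gamma'$ has the form $y\mapsto y+c\det(y,\xi)\xi$, and $\|\gamma'-\gamma\|=|c|\,|\xi|\,|\gamma\xi|$. So $c=O(1)$, and discreteness leaves boundedly many possibilities.

Fix a continuous $W$ with $1_{B_1}\le W\le1_{B_2}$. Put $W_T(x)=T^2W(Tx)$ and $J=I_{W_T}$. By (11), $\sum_{\gamma\in\mathcal G}J(\gamma\xi)\ge T^2\delta|X|/2$. Therefore
$$\sum_{v\in A}J(v)\gg T^2. \tag{12}$$
On the other hand, (9) and (10) give, uniformly in $T$,
$$0\le J\le J(0)\ll1,\qquad\sum_{|\eta|\le2C|\xi|T}J(\eta)\ll T^2. \tag{13}$$

**Many peaks force large energy.** Let $r(\eta)$ be the number of representations $\eta=v-w$ with $v,w\in A$. We use the familiar large-spectrum argument of additive combinatorics. Positive definiteness of $J$, Cauchy–Schwarz, (12) and (13) give
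$$T^4\ll\Big(\sum_{v\in A}J(v)\Big)^2\le J(0)\sum_{v,w\in A}J(v-w)=J(0)\sum_\eta r(\eta)J(\eta)\ll E(A)^{1/2}\,T .$$
Thus $E(A)\gg T^6$. Since $A\subset A_{CT}$, this contradicts Proposition 7.

So the origin is the only atom of $\hat\rho$. Finally, $\rho(\{0\})\ge d>0$, so $\rho\ne d^2\,\mathrm{Leb}$ and $\hat\rho\ne d^2\delta_0$. This completes the proof of Theorem A. ∎

## References

[BMP] M. Baake, R. V. Moody, P. A. B. Pleasants, *Diffraction from visible lattice points and kth power free integers*, Discrete Math. 221 (2000).

[BHS] M. Baake, C. Huck, N. Strungaru, *On weak model sets of extremal density*, Indag. Math. 28 (2017).

[BF] C. Burrin, S. Fairchild, with an appendix by J. Chaika, *Pairs in discrete lattice orbits with applications to Veech surfaces*, arXiv:2211.14621.

[BNRW] C. Burrin, A. Nevo, R. Rühr, B. Weiss, *Effective counting for discrete lattice orbits in the plane via Eisenstein series*, Enseign. Math. 66 (2020).

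[EM] A. Eskin, C. McMullen, *Mixing, counting, and equidistribution in Lie groups*, Duke Math. J. 71 (1993).

[FM] M. Frączyk, S. Machado, *ASLₙ(ℤ) invariant random subsets of ℤⁿ*, arXiv:2605.16921.

[GJ] E. Gutkin, C. Judge, *Affine mappings of translation surfaces: geometry and arithmetic*, Duke Math. J. 103 (2000).

[GO] A. Gorodnik, H. Oh, *Orbits of discrete subgroups on a symmetric space and the Furstenberg boundary*, Duke Math. J. 139 (2007).

[GTZ] B. Green, T. Tao, T. Ziegler, *An inverse theorem for the Gowers $U^{s+1}[N]$-norm*, Ann. of Math. 176 (2012).

[GW] W. T. Gowers, J. Wolf, *The true complexity of a system of linear equations*, Proc. London Math. Soc. 100 (2010).

[KO] R. Kumar, C. Ospina, *On the diffraction spectrum of the set of visible points in lattices and certain cut-and-project sets*, arXiv:2606.30132.

[KR] G. Keller, C. Richard, *Dynamics on the graph of the torus parametrization*, Ergodic Theory Dynam. Systems 38 (2018).

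[LSS] D. Lenz, T. Spindeler, N. Strungaru, *Pure point diffraction and mean, Besicovitch and Weyl almost periodicity*, arXiv:2006.10821.

[Moo] C. C. Moore, *The Mautner phenomenon for general unitary representations*, Pacific J. Math. 86 (1980).

[Mor] D. W. Morris, *Ratner's Theorems on Unipotent Flows*, University of Chicago Press, 2005.

[PH] P. A. B. Pleasants, C. Huck, *Entropy and diffraction of the k-free points in n-dimensional lattices*, Discrete Comput. Geom. 50 (2013).

[Ra] M. Ratner, *On Raghunathan's measure conjecture*, Ann. of Math. 134 (1991).

[Sa] S. Saks, *Theory of the Integral*, 2nd ed., 1937.

[Tao] T. Tao, *The logarithmically averaged Chowla and Elliott conjectures for two-point correlations*, Forum Math. Pi 4 (2016).

[Tk] K. Takeuchi, *A characterization of arithmetic Fuchsian groups*, J. Math. Soc. Japan 27 (1975).

[V1] W. A. Veech, *Teichmüller curves in moduli space, Eisenstein series and an application to triangular billiards*, Invent. Math. 97 (1989).

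[V2] W. A. Veech, *Siegel measures*, Ann. of Math. 148 (1998).

[Wo] K. Wohlfahrt, *An extension of F. Klein's level concept*, Illinois J. Math. 8 (1964).

[Wu] C. Wu, *Deloné property of the holonomy vectors of translation surfaces*, Israel J. Math. 214 (2016).
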